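# WELL-POSEDNESS OF THE PLASMA-VACUUM INTERFACE PROBLEM IN GENERAL RELATIVITY

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a self-gravitating body of ideal plasma with a free surface. The Einstein equations are coupled to relativistic magnetohydrodynamics (MHD) inside the body and to the Maxwell equations outside. For smooth compatible data in wave coordinates we prove local existence and uniqueness in three space dimensions, without symmetry or smallness assumptions. We require an explicit covariant inequality on the initial surface, which says that the inner and outer magnetic fields are not collinear and dominate the electric field. If there is no exterior field, the Taylor sign condition may be assumed instead. The proof uses the ellipticity of the interface under non-collinearity, a variational form of the linearized problem, a tame estimate in anisotropic spaces and a Nash-Moser iteration.

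## 1. Introduction

In general relativity an ideal plasma obeys the system

$$
\begin{gathered}
\nabla_\alpha(nu^\alpha)=0,\qquad u^\alpha\nabla_\alpha s=0,\qquad \nabla_\alpha(u^\alpha b^\beta-u^\beta b^\alpha)=0,\qquad \nabla_\alpha\mathcal T^{\alpha\beta}=0,\\
\mathcal T^{\alpha\beta}=(e+p+|b|^2)u^\alpha u^\beta+q\,g^{\alpha\beta}-b^\alpha b^\beta .
\end{gathered}\tag{1}
$$

Here $g$ is the metric, of signature $(-,+,+,+)$, $n$ the particle density, $s$ the entropy, $u$ the unit velocity and $b\perp u$ the magnetic field. The energy density $e=e(n,s)$ is a smooth function, $p=ne_n-e$ is the pressure and $q=p+|b|^2/2$ the total pressure. We assume that, up to the surface of the body,

$$n>0,\qquad e_n>0,\qquad 0<c_s^2:=ne_{nn}/e_n\le1. \tag{2}$$

Outside the body the electromagnetic field $F$ satisfies

$$dF=0,\qquad \nabla_\alpha F^{\alpha\beta}=0,\qquad \mathcal T^{\alpha\beta}=F^{\alpha\gamma}F^\beta{}_\gamma-\tfrac14g^{\alpha\beta}F^2,\qquad F^2:=F_{\alpha\beta}F^{\alpha\beta}. \tag{3}$$

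In both regions, with a constant $\kappa\ge0$,

$$\operatorname{Ric}(g)=\kappa\big(\mathcal T-\tfrac12 g\operatorname{tr}\mathcal T\big). \tag{4}$$

Let $\Sigma$ be the world tube of the surface and $\iota^*$ the pull-back to $\Sigma$. The interface conditions are

$$u,\ b\ \text{ tangent to }\Sigma,\qquad \iota^*F=0,\qquad q=\tfrac14F^2,\qquad g\in C^1\ \text{ across }\Sigma. \tag{5}$$

Let $E$ and $H$ be the exterior electric and magnetic fields measured by the observer $u$ on $\Sigma$. By (5), $E$ is normal, $H$ is tangent and $2q=|H|^2-|E|^2$. We seek *piecewise smooth* solutions, meaning $C^\infty$ up to $\Sigma$ from each side.

The nonrelativistic model goes back to Bernstein et al. [4]. Trakhinin [17] found an a priori estimate for its linearization when the two magnetic fields are not collinear. Under the same condition Secchi and Trakhinin [13] solved the nonlinear problem. Their argument rests on the fact that two independent tangent fields control the gradient of the front, which thereby gains half a derivative.

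In Minkowski space, Trakhinin [18] obtained a linear estimate for small $E$, and Trakhinin and Wang [20] solved the problem with $F=0$ under the Taylor sign condition. Recently Secchi, Trakhinin and Wang [14] proved linear estimates in three dimensions under a quantitative condition, and nonlinear existence in two dimensions. They list existence in three dimensions as open.

Other relativistic free boundary problems have been solved for liquids on a fixed background [8, 12], and, with self-gravitation, for elastic bodies [3] and the hard phase fluid [10]. The extension of the plasma-vacuum problem to general relativity was proposed in [18, Sect. 9]. We know of no existence theorem for it without symmetry, and the purpose of this paper is to prove one.

### 1.1. Initial data and the reference domain

Let $O\subset\mathbb R^3$ be open, and let $\Omega^+\Subset O$ be a smooth bounded domain with boundary $\Gamma$. At $t=x^0=0$ we prescribe piecewise smooth $g,\partial_tg$ on $O$, smooth $(n,s,u,b)$ on $\overline{\Omega^+}$, and smooth $F$ on $O\setminus\Omega^+$. Put

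$$\mu=\sqrt{-\det g},\qquad \Xi^\alpha=-\Box_gx^\alpha,\qquad \rho=\mu nu^0|_{t=0},\qquad B^i=\mu(u^0b^i-b^0u^i)|_{t=0}.$$

The data are *admissible* if they satisfy (2), (5), $g_{00}<0$, $(g_{ij})>0$, the gauge condition $\Xi=0$, the Einstein and Maxwell constraints, and $\operatorname{div}B=0$. By (5), $B$ is tangent to $\Gamma$. As usual [5], we first replace (4) by the reduced equations

$$\mathbb G:=-2\Big(\operatorname{Ric}_{\alpha\beta}-\nabla_{(\alpha}\Xi_{\beta)}-\kappa\big(\mathcal T_{\alpha\beta}-\tfrac12g_{\alpha\beta}\operatorname{tr}\mathcal T\big)\Big)=0, \tag{6}$$

whose principal part is $g^{\gamma\delta}\partial_\gamma\partial_\delta g_{\alpha\beta}$.

Fix an open set $O_0$ with $\overline{\Omega^+}\subset O_0\Subset O$. Outside a neighborhood of $\overline{O_0}$ we cut off $F$ and $\partial_tg$ and interpolate $g$ with the Minkowski metric. The inequalities on $g$ survive, by convexity. We then regard the data as given on a large torus $\mathbb T^3$. The constraints still hold near $\overline{O_0}$. Set

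$$\Omega^-=\mathbb T^3\setminus\overline{\Omega^+},\qquad Q^\pm=[0,T]\times\Omega^\pm,\qquad Q=[0,T]\times\mathbb T^3 .$$

Let $r$ be the signed Euclidean distance to $\Gamma$, positive in $\Omega^-$, and let $\nu=\nabla r$. Choose $r_0$ so that $\{|r|<3r_0\}\Subset O_0$ is a product collar. Fix an even cut-off $\chi(r)$, supported in $|r|<r_0$ and equal to $1$ near $0$.

### 1.2. An equivalent formulation in the fixed domain

Let $x=X(t,y)$, $y\in\Omega^+$, be the flow of the coordinate velocity $(u^i/u^0)$. We extend it to $\mathbb T^3$ as $y+\mathcal E(X-y)$, where $\mathcal E$ is Seeley's extension operator [15] in the variable $r$, followed by a cut-off. We take this cut-off so narrow that $X=y$ for $r\ge r_0$ and $(1,\partial_tX)$ is timelike everywhere at $t=0$. The map $X$ is smooth across $\Gamma$. In the variables $(t,y)$ we have $\Sigma=[0,T]\times\Gamma$. From now on $\nabla$, div and $\partial_\alpha$ refer to these variables, unless they carry a subscript $x$.

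Let $G_{\alpha\beta}=g_{\alpha\beta}(t,X)$, and let $\hat g$ be the pull-back of the tensor $g$. Put $J=\det\nabla X$ and $\hat\mu=\mu J$. In the plasma set

$$v=\partial_tX,\qquad z=B\cdot\nabla X,\qquad V=(1,v),\qquad \sigma=\sqrt{-G(V,V)},$$

and identify $z$ with $(0,z)$. The first three equations in (1) say that $s$ and the densities $\rho\,\partial_t$ and $\partial_t\wedge B$ are transported by $X$. Their solution is

$$s=s(y),\qquad u=V/\sigma,\qquad n=\frac{\rho\sigma}{\mu J},\qquad b=\frac{\sigma z^\perp}{\mu J},$$

where $\perp$ is the $G$-orthogonal projection onto $u^\perp$. We use the classical Lagrangian (cf. [1])

$$\Lambda(v,z,J;G,y)=-\mu J\Big(e+\frac{|b|^2}2\Big)=-\mu J\,e(n,s)-\frac{G(V,z)^2-G(V,V)G(z,z)}{2\mu J}.$$

**Lemma 1.** *We have $\Lambda_J=\mu q$ and $\Lambda_G=\frac12\mu J\mathcal T$. The Hessian of $\Lambda$ is positive definite in $v$ and negative definite in $(z,J)$. The last equation in (1) is equivalent to*

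$$\mathbb P:=\partial_t\Lambda_v+B\cdot\nabla\Lambda_z+J\nabla_x\Lambda_J-\Lambda_G\cdot\nabla_xG=0 .$$

*Proof.* The first two formulas follow by differentiation. For spatial vectors $v',z'$ and a number $J'$,

$$\Lambda_{vv}(v',v')=\frac{\mu Jne_n}{\sigma^2}\Big(G(v',v')+(1-c_s^2)G(u,v')^2\Big)+\frac{G(v',v')G(z,z)-G(v',z)^2}{\mu J},$$

$$-\Lambda''\big((z',J'),(z',J')\big)=\frac{\mu n^2e_{nn}}{J}J'^2+\frac{\sigma^2}{\mu J}\Big|\Big(z'-\frac{J'}{J}z\Big)^\perp\Big|^2. \tag{7}$$

Both forms are positive definite, by (2) and $(G_{ij})>0$.

The action $\int\Lambda$ is invariant when a diffeomorphism acts on both $X$ and $g$. Hence, for a compactly supported spatial field $\xi$,
$$-\int\mathbb P\cdot\xi\,dy\,dt=\tfrac12\int\mathcal T^{\alpha\beta}(L_\xi g)_{\alpha\beta}\,d\mathrm{vol}.$$
Thus $\mathbb P_i/(\mu J)$ is the $i$-th covariant component of the divergence of $\mathcal T$. The component along $u$ vanishes by the first three equations in (1). $\square$

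In the vacuum we keep the letter $F$ for the pulled-back field and write $F=F_0+dA$. Here $F_0$ is the spatial part of the initial field and $A=A_i\,dy^i$, with $A|_{t=0}=0$. Put
$$\mathbb M^\beta=\partial_\alpha(\hat\mu F^{\alpha\beta}),\qquad \mathbb B=\mu\big(q-\tfrac14F^2\big)\big|_\Sigma,$$
with indices raised by $\hat g$. Near $\overline{O_0}$, antisymmetry and the initial Gauss law give

$$\mathbb M^0=-\int_0^t\partial_i\mathbb M^i\,dt'. \tag{8}$$

The problem for $\mathcal U=(X,G,A)$ becomes

$$\Phi(\mathcal U):=(\mathbb P,\mathbb M^i,\mathbb G,\mathbb B)=0, \tag{9}$$

$$[G]=[\partial_rG]=0,\qquad \iota^*A=0\qquad\text{on }\Sigma, \tag{10}$$

where $[\cdot]$ denotes the jump. The values of $\mathcal U$ and $\partial_t\mathcal U$ at $t=0$ are given by the data. Notice that (10) is linear.

### 1.3. Compatibility conditions

The interior equations in (9) can be solved for $\partial_t^2X$, by Lemma 1, and then for $\partial_t^2G$ and $\partial_t^2A$. So the data determine a formal power series in $t$ on each side of $\Gamma$. We call the data *compatible* if this series satisfies $\mathbb B=0$ and (10) to all orders. This means that the Taylor series of the original unknowns satisfy (5). It is necessary for the existence of a piecewise smooth solution, and it depends only on the data near $\Gamma$.

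## 2. Function spaces

Let $Z_0=\partial_t$. Fix finitely many smooth fields $Z_1,Z_2,\dots$ on $\mathbb T^3$ that generate the module of fields tangent to $\Gamma$. We choose them invariant under $r\mapsto-r$ on $\{|r|<2r_0\}$. Put $D=\chi\partial_r$. A commutator $[Z_i,Z_j]$ is a combination of the $Z$'s, and $[D,Z_j]$ is a combination of $D$ and the $Z$'s.

A product of $k$ factors $D$ and $j$ factors $Z$, in any order, is a *word of type* $(k,j)$ and of *weight* $2k+j$. This is the anisotropic counting of S. Chen, also used in [13]. For piecewise smooth $w$ set

$$|w|_m=\max_{\text{weight}(\mathcal D)\le m}\ \sup|\mathcal Dw|,\qquad \|w\|_m=|w|_{2m},$$

with derivatives taken separately on the two sides. On $\Sigma$ only the $Z$'s are used. The operator $\mathcal E$ is bounded in these norms, since it is a rapidly convergent series of cut-off dilations in $r$. A function is *flat* if all its time derivatives vanish at $t=0$.

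**Lemma 2.** *There are linear operators $S_\theta$, $\theta\ge1$, on flat functions such that, for all $m,j\in\mathbb N$ and uniformly in $T\le1$,*

$$\|S_\theta w\|_{m+j}\le C\theta^j\|w\|_m,\qquad \|w-S_\theta w\|_m\le C\theta^{-j}\|w\|_{m+j}.$$

The proof is in Appendix A. Optimizing in $\theta$ gives, for flat $w$,

$$\|w\|_{m+i}\le C\|w\|_m^{1-i/j}\|w\|_{m+j}^{i/j},\qquad 0\le i\le j. \tag{11}$$

The usual Moser estimates for products and compositions follow.

## 3. Main result and discussion

We assume one of two conditions on the initial surface.

**(A)** At each point of $\Gamma$, for every $k\ne0$ tangent to $\Sigma$ and orthogonal to $u$,
$$g(b,k)^2+g(H,k)^2>|E|^2|k|^2 .$$

**(B)** The initial exterior field $F$ vanishes identically, and $\partial_rq<0$ on $\Gamma$.

**Theorem 3.** *Let the initial data be admissible and compatible, and assume (A) or (B). For every open $O_0$ with $\overline{\Omega^+}\subset O_0\Subset O$ there is $T>0$ such that (1)–(5) has a piecewise smooth solution on $[0,T]\times O_0$ with these data and with $\Box_gx^\alpha=0$. Any other such solution coincides with it in a neighborhood of $\{0\}\times O_0$.*

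Condition (A) is equivalent to
$$2|E|^2<|b|^2+|H|^2-\sqrt{(|b|^2+|H|^2)^2-4|b\times H|^2}.$$
For $E=0$ it is the non-collinearity condition of [13]. It forces the components of $\Gamma$ to be tori, so it concerns magnetized tori. Condition (B) allows any topology and concerns stars whose field is confined. Appendix B gives data of both kinds.

For $\kappa=0$ and Minkowski data, the theorem answers the three-dimensional existence question of [14] for compact interfaces satisfying (A). Some bound on $E$ is needed, because a large electric field makes the interface violently unstable [18, 19]. We do not claim that (A) is necessary, or that it contains the linear stability condition of [14]. We work with $C^\infty$ data, and uniqueness is asserted in wave coordinates.

Our starting point is the ellipticity of the front, taken from [13]. Here it becomes a Gårding inequality for the second variation of the action, the relativistic analogue of the energy in [4]. This allows us to solve the linearized problem by Galerkin's method, although its boundary conditions contain characteristic variables, which is the obstacle met in [14]. We use Alinhac's good unknown [2] for the metric too, as suggested in [18]. The motion of the curvature jump then gives only a lower order term. Lagrangian coordinates were combined with a Nash-Moser scheme for liquids by Lindblad [9].

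Section 4 derives the linearized problem and its weak form. Section 5 proves the basic energy estimate and Section 6 the tame estimate. Existence and uniqueness are proved in Sections 7 and 8. In case (B) we take $F=0$, and everything involving $A$ or $\mathbb M$ is to be omitted.

## 4. The linearized problem

### 4.1. Basic state

Define a projection $\pi$ onto the functions satisfying (10). It corrects $G$ on the vacuum side by $\chi(r)$ times the first order Taylor polynomial in $r$ of the jump, and subtracts from $A$ its tangential trace times $\chi(r)$. It preserves flatness, and $\|\pi\mathcal V\|_m\le C\|\mathcal V\|_{m+1}$.

Take a Borel sum of the series in Section 1.3 and apply $\pi$. By compatibility, $\pi$ changes it by a flat function. We obtain an approximate solution $\mathcal U^a$ that takes the data, satisfies (10), and has $\Phi(\mathcal U^a)$ flat.

A *basic state* is $\mathcal U=\mathcal U^a+\mathcal V$, where $\mathcal V$ is flat, satisfies (10), and $\|\mathcal V\|_d\le K$. The integer $d$ is large and fixed. For $T\le T_0(K)$ the map $X$ is a diffeomorphism, (2) holds, $\partial_t$ is timelike and the slices are spacelike. In particular $\hat g^{00}<0$ and $(\hat g^{ij})>0$. Constants below may depend on $K$, but not on $T$.

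We write $\ell(\cdots)$ for any linear combination of the listed quantities whose coefficients are smooth functions of $(t,y)$ and of derivatives of bounded order of the basic state.

### 4.2. Good unknowns

For a flat variation $\delta\mathcal U$ satisfying (10), put

$$\zeta=(\nabla X)^{-1}\delta X,\qquad h=\delta G-\zeta\cdot\nabla G,\qquad a=\delta A-i_\zeta F,\qquad \varphi=\zeta\cdot\nu|_\Sigma,$$

$$\mathcal K\zeta=(\partial_t\zeta,\ B\cdot\nabla\zeta,\ \operatorname{div}\zeta).$$

For every quantity $w$, the operation $w\mapsto\delta w-\zeta\cdot\nabla w$ commutes with $\partial/\partial x^\alpha$. Moreover, $\delta(v,z,J)=\Theta\mathcal K\zeta+\ell(\zeta)$ with $\Theta=\operatorname{diag}(\nabla X,\nabla X,J)$. Let $\mathcal S=\Theta^{\sf T}\Lambda''\Theta$, where $\Lambda''$ is the Hessian in $(v,z,J)$. Define

$$P=(P_0,P_1,P_2):=\Theta^{\sf T}\big(\delta\Lambda_v,\ \delta\Lambda_z,\ \delta\Lambda_J-\zeta\cdot\nabla\Lambda_J\big)=\mathcal S\mathcal K\zeta+\ell(\zeta,h).$$

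In the vacuum, $dF=0$ on the support of $\zeta$. Hence $\delta F=L_\zeta F+da$, and also $\delta\hat g=L_\zeta\hat g+\ell(h)$. By covariance,
$$\delta\mathbb M^\beta=(L_\zeta\mathbb M)^\beta+\partial_\alpha\mathfrak D^{\alpha\beta},\qquad \mathfrak D^{\alpha\beta}=\hat\mu(da)^{\alpha\beta}+\ell(h),$$
with $\mathfrak D$ antisymmetric. Since $\iota^*F=0$, on $\Sigma$ we have $F=dr\wedge\omega$, where $\omega:=i_{\partial_r}F$.

These rules give

$$\Phi'(\mathcal U)\delta\mathcal U=\Phi'_e(\mathcal U)\delta\mathcal U+\big(0,\ (L_\zeta\mathbb M)^i,\ \zeta\cdot\nabla\mathbb G,\ \zeta^{\tan}\cdot\nabla\mathbb B\big), \tag{12}$$

where $\zeta^{\tan}=\zeta-(\zeta\cdot\nu)\nu$. Multiply the four components of $\Phi'_e(\mathcal U)\delta\mathcal U=f$ by $(\nabla X)^{\sf T}$, $1$, $-\hat\mu$ and $J$. Together with (10), we obtain the *effective problem*

$$
\begin{aligned}
&\partial_tP_0+B\cdot\nabla P_1+\nabla P_2+\ell(\zeta,\mathcal K\zeta,h,\partial h)=f_1&&\text{in }Q^+, &&\text{(13a)}\\
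&\partial_\alpha\mathfrak D^{\alpha i}=f_2^i&&\text{in }Q^-, &&\text{(13b)}\\
&-\partial_\alpha(\hat\mu\hat g^{\alpha\beta}\partial_\beta h)+\ell^\pm=f_3&&\text{in }Q^\pm, &&\text{(13c)}\\
&P_2-\tfrac12F_{\alpha\beta}\mathfrak D^{\alpha\beta}-\mathfrak a\varphi+\ell(h)=f_4&&\text{on }\Sigma, &&\text{(13d)}\\
&\iota^*a=-\varphi\,\iota^*\omega,\quad [h]=0,\quad [\partial_rh]=-\varphi[\partial_r^2G]&&\text{on }\Sigma. &&\text{(13e)}
\end{aligned}
$$

Here
$$\ell^+=\ell(\zeta,\mathcal K\zeta,h,\partial h),\qquad \ell^-=\ell(da,h,\partial h),\qquad \mathfrak a=-J\big(\partial_r(\mu q)-\tfrac14\partial_r(\mu F^2)\big).$$
In case (B), $\mathfrak a>0$ at $t=0$, because $q=0$ on $\Gamma$. For flat solutions, (13b) implies $\partial_\alpha\mathfrak D^{\alpha0}=f_2^0:=-\int_0^t\partial_if_2^i\,dt'$.

Problem (13) is invariant under $a\mapsto a+d\psi$ with $\psi|_\Sigma=0$. We use this freedom next.

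### 4.3. Choice of the gauge

At $t=0$ write
$$\hat g=-\sigma^2(dt+\vartheta)^2+\gamma,$$
where $\vartheta=\vartheta_idy^i$ and $\gamma$ is a Riemannian metric in $y$. Let $\Upsilon:H^{1/2}(\Gamma)\to H^1(\Omega^-)$ be the extension operator that minimizes

$$\int\big(\sigma^{-1}|dw|_\gamma^2+w^2\big)\,d\mathrm{vol}_\gamma . \tag{14}$$

We need a second extension of $\varphi$, one that is also bounded in terms of $\|\zeta\|_{L^2}$. Given $\zeta\in L^2(\Omega^+)$, define $w\in H^1(\Omega^+)$ by
$$\int_{\Omega^+}(\nabla w\cdot\nabla\psi+w\psi)=\int_{\Omega^+}\zeta\cdot\nabla\psi\qquad\text{for all }\psi\in H^1(\Omega^+).$$
Let $\Psi\zeta$ be the reflection of $\chi\partial_rw$ into $\Omega^-$. If $\operatorname{div}\zeta\in L^2$ and $\varphi\in H^{1/2}$, then $\Delta w-w=\operatorname{div}\zeta$ and $\partial_rw=\varphi$ on $\Gamma$. Elliptic regularity gives $\Psi\zeta|_\Gamma=\varphi$ and

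$$\|\Psi\zeta\|_{L^2}\le C\|\zeta\|_{L^2},\qquad \|\Psi\zeta\|_{H^1}\le C\big(\|\zeta\|_{L^2}+\|\operatorname{div}\zeta\|_{L^2}+\|\varphi\|_{H^{1/2}}\big). \tag{15}$$

We look for $a$ in the form

$$a_0=-\Upsilon(\omega_0\varphi),\qquad a_i=A'_i-\omega_i\Psi\zeta,\qquad \nu\times A'|_\Gamma=0. \tag{16}$$

Then the first condition in (13e) holds. Conversely, any smooth flat $a$ satisfying that condition is brought to this form by
$$\psi=-\int_0^t\big(a_0+\Upsilon(\omega_0\varphi)\big)dt',$$
which vanishes on $\Sigma$.

### 4.4. Weak formulation

The unknown is now $U=(\zeta,A',h)$. Let $\mathsf H=L^2(\Omega^+)\times L^2(\Omega^-)\times L^2(\mathbb T^3)$. Let $\mathsf V_0$ consist of the $U\in\mathsf H$ with $\nu\times A'|_\Gamma=0$ and finite norm

$$\|U\|_{\mathsf V_0}^2=\|U\|_{\mathsf H}^2+\|(B\cdot\nabla\zeta,\ \operatorname{div}\zeta,\ \operatorname{curl}A',\ \nabla h)\|_{L^2}^2+\|\varphi\|^2_{H^{1/2}(\Gamma)} .$$

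In case (B), $H^{1/2}(\Gamma)$ is replaced by $L^2(\Gamma)$. For $0<\varepsilon\le1$, the space $\mathsf V_\varepsilon$ is defined by adding $\varepsilon\|\nabla\zeta\|^2_{L^2}$ to this expression.

Let $\tilde U$ be a test function vanishing near $t=0$ and $t=T$, with $\tilde a$ given by (16). Multiply (13a) by $\tilde\zeta$, the four Maxwell equations by $-\tilde a_\beta$, and (13c) by $\tilde h$. From $F=dr\wedge\omega$ on $\Sigma$ we get

$$-\int_{Q^-}\partial_\alpha\mathfrak D^{\alpha\beta}\tilde a_\beta=\frac12\int_{Q^-}\mathfrak D^{\alpha\beta}(d\tilde a)_{\alpha\beta}-\frac12\int_\Sigma F_{\alpha\beta}\mathfrak D^{\alpha\beta}\tilde\varphi .$$

The plasma contributes the boundary term $\int_\Sigma P_2\tilde\varphi$, so the two combine through (13d). We obtain the following identity with $\varepsilon=0$:

$$
\begin{aligned}
&\int_{Q^+}\big(-P\cdot\mathcal K\tilde\zeta+\ell(\zeta,\mathcal K\zeta,h,\partial h)\cdot\tilde\zeta+\varepsilon\nabla\zeta:\nabla\tilde\zeta\big)+\frac12\int_{Q^-}\mathfrak D^{\alpha\beta}(d\tilde a)_{\alpha\beta}\\
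&\quad+\int_Q\big(\hat\mu\hat g^{\alpha\beta}\partial_\beta h\cdot\partial_\alpha\tilde h+\ell^\pm\cdot\tilde h\big)+\int_\Sigma\big(\mathfrak a\varphi\tilde\varphi+\ell(h)\tilde\varphi+\ell(\varphi)\cdot\tilde h\big)\\
&=\int_{Q^+}f_1\cdot\tilde\zeta-\int_{Q^-}f_2^\beta\tilde a_\beta+\int_Qf_3\cdot\tilde h-\int_\Sigma f_4\tilde\varphi .
\end{aligned}\tag{17}
$$

The term with $\varepsilon>0$ is a regularization, which will be removed in Section 6.

By (15) and (16), $da$ is the sum of a bounded operator $\mathsf H\to L^2$ applied to $\partial_tU$ and a bounded operator $\mathsf V_0\to L^2$ applied to $U$. The boundary terms that couple $h$ with $\varphi$ are of lower order. Indeed, after extending the coefficient $c$ into $\Omega^+$,

$$\Big|\int_\Gamma c\,h\,\varphi\Big|=\Big|\int_{\Omega^+}\operatorname{div}(c\,h\,\zeta)\Big|\le C\big(\|h\|_{H^1}\|\zeta\|_{L^2}+\|h\|_{L^2}\|\operatorname{div}\zeta\|_{L^2}\big).$$

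Write $\dot U=\partial_tU$. At each time, the left side of (17) therefore has the form

$$-\mathsf m(\dot U,\dot{\tilde U})-\mathsf c(U,\dot{\tilde U})-\mathsf c(\tilde U,\dot U)+\mathsf k(U,\tilde U)+\varepsilon\int_{\Omega^+}\nabla\zeta:\nabla\tilde\zeta+\text{lower order terms}. \tag{18}$$

The forms $\mathsf m,\mathsf c,\mathsf k$ are bounded on $\mathsf H\times\mathsf H$, $\mathsf V_0\times\mathsf H$ and $\mathsf V_0\times\mathsf V_0$, and $\mathsf m,\mathsf k$ are symmetric. The lower order terms are bounded by
$$C\|U\|_{\mathsf H}\big(\|\dot{\tilde U}\|_{\mathsf H}+\|\tilde U\|_{\mathsf V_0}\big)+C\|\tilde U\|_{\mathsf H}\big(\|\dot U\|_{\mathsf H}+\|U\|_{\mathsf V_0}\big).$$

The form $\mathsf m(U,U)$ is the integral of positive definite quadratic forms in $\zeta$, in $(A'_i-\omega_i\Psi\zeta)$ and in $h$. This follows from Lemma 1 and the fact that the slices are spacelike. By (15), $\mathsf m$ is coercive on $\mathsf H$.

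## 5. The basic energy estimate

The stability condition enters only through the next lemma.

**Lemma 4.** *For $T\le T_0(K)$ and $U\in\mathsf V_0$ with $\zeta\in H^1$,*
$$\mathsf k(U,U)\ge c\|U\|^2_{\mathsf V_0}-C\|U\|^2_{\mathsf H},\qquad c>0 .$$

*Proof.* The form $\mathsf k$ changes by $O(t)$ in norm, so it suffices to take $t=0$. Then $X=y$ and $\mu=\sigma\sqrt{\det\gamma}$. In case (B) the claim follows from (7), $(\hat g^{ij})>0$ and $\mathfrak a>0$. Assume (A).

*Step 1: magnetic and electric energies.* Introduce the spatial one-forms
$$\eta^+=-i_\zeta i_B(dy^1\wedge dy^2\wedge dy^3),\qquad \eta^-=(a_i-a_0\vartheta_i)\,dy^i,$$
and the quantities
$$W^\pm=\int_{\Omega^\pm}\sigma|d\eta^\pm|_\gamma^2\,d\mathrm{vol}_\gamma,\qquad W^e=\int_{\Omega^-}\sigma^{-1}|da_0|_\gamma^2\,d\mathrm{vol}_\gamma .$$
In this proof $d$ acts in $y$ only. The two-form $d\eta^+$ corresponds to the vector $B\cdot\nabla\zeta-B\operatorname{div}\zeta-\zeta\cdot\nabla B$. Also
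$$da=da_0\wedge(dt+\vartheta)+d\eta^-+a_0\,d\vartheta .$$
With (7), this gives

$$
\begin{aligned}
\mathsf k(U,U)={}&W^++W^--W^e+\int_{\Omega^+}\mu n^2e_{nn}(\operatorname{div}\zeta)^2+\int_{\mathbb T^3}\hat\mu\hat g^{ij}\partial_ih\cdot\partial_jh\\
&+\int_\Gamma\mathfrak a\varphi^2+O\big(\|U\|_{\mathsf V_0}(\|U\|_{\mathsf H}+\|a_0\|_{L^2})\big).
\end{aligned}\tag{19}
$$

*Step 2: reduction to the boundary.* Identify $(u^\perp,g)$ with the tangent space in $y$, equipped with $\gamma$. Put $\psi=\varphi/|dr|_\gamma$, $b^+=b$ and $b^-=H$. On $\Gamma$ we have $B=\sqrt{\det\gamma}\,b$, and $F=dr\wedge\omega$ with $|E|=|\omega_0||dr|_\gamma/\sigma$. Hence, up to signs, the tangential trace of $\eta^\pm$ is $\psi\,i_{b^\pm}\mathrm{vol}_\Gamma$. The trace of $a_0$ is $\sigma E_n\psi$, where $E_n$ is smooth and $|E_n|=|E|$.

Let $\mathcal N_\pm$ be the Dirichlet-to-Neumann operator of (14) in $\Omega^\pm$. It is a positive invertible pseudodifferential operator of order one, with principal symbol $\sigma^{-1}|k|_\gamma$ (see [16, Ch. 7]). For $w\in H^1(\Omega^\pm)$, Stokes' formula gives
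$$|\langle\operatorname{div}_\Gamma(\psi b^\pm),w\rangle|=\Big|\int_{\Omega^\pm}d\eta^\pm\wedge dw\Big|\le(W^\pm)^{1/2}\Big(\int_{\Omega^\pm}\sigma^{-1}|dw|_\gamma^2\,d\mathrm{vol}_\gamma\Big)^{1/2}.$$
Take for $w$ the minimizing extension of $\mathcal N_\pm^{-1}\operatorname{div}_\Gamma(\psi b^\pm)$. Using also the definition of $\Upsilon$, we find
$$W^\pm\ge\big\langle\mathcal N_\pm^{-1}\operatorname{div}_\Gamma(\psi b^\pm),\operatorname{div}_\Gamma(\psi b^\pm)\big\rangle,\qquad W^e\le\langle\mathcal N_-(\sigma E_n\psi),\sigma E_n\psi\rangle .$$

*Step 3: ellipticity.* It follows that $(1-\delta)(W^++W^-)-W^e\ge\langle\mathcal A\psi,\psi\rangle$, where $\mathcal A$ has order one and principal symbol
$$\frac{\sigma}{|k|}\Big((1-\delta)\big((b\cdot k)^2+(H\cdot k)^2\big)-|E|^2|k|^2\Big).$$
By (A) and compactness of $\Gamma$, this symbol is positive for some $\delta>0$. Gårding's inequality yields
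$$W^++W^--W^e\ge\delta(W^++W^-)+c\|\varphi\|^2_{H^{1/2}}-C\|\varphi\|^2_{L^2}.$$

Now $d\eta^+$, $\operatorname{div}\zeta$ and $\zeta$ control $B\cdot\nabla\zeta$. By (15) and (16), the same quantities together with $d\eta^-$ and $\|\varphi\|_{H^{1/2}}$ control $\operatorname{curl}A'$. So (19) gives
$$\mathsf k(U,U)\ge c\|U\|_{\mathsf V_0}^2-C\big(\|U\|_{\mathsf H}^2+\|\varphi\|^2_{L^2}+\|a_0\|^2_{L^2}\big).$$
The maps $U\mapsto\varphi\in L^2$ and $U\mapsto a_0\in L^2$ are compact on $\mathsf V_0$. Ehrling's lemma removes the last two terms. $\square$

After integration by parts in $t$, (17) becomes

$$\mathsf L_\varepsilon U:=\mathsf M\ddot U+(\mathsf C-\mathsf C^*+\mathsf R_0)\dot U+(\mathsf K+\mathsf R_1)U=\mathsf F. \tag{20}$$

Here $\mathsf M,\mathsf R_0\in\mathcal L(\mathsf H)$, $\mathsf C,\mathsf R_1\in\mathcal L(\mathsf V_\varepsilon,\mathsf H)$ and $\mathsf K\in\mathcal L(\mathsf V_\varepsilon,\mathsf V_\varepsilon')$, with bounds independent of $\varepsilon$. The operators $\mathsf M$ and $\mathsf K$ are symmetric and uniformly coercive. To arrange this, write each lower order term $\mathsf R\in\mathcal L(\mathsf H,\mathsf V_\varepsilon')$ as $(\mathsf R+\mathsf R^*)-\mathsf R^*$. Put the first part, and a large multiple of the identity, into $\mathsf K$, and compensate in $\mathsf R_1$.

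**Lemma 5.** *Let $U\in C^2([0,T];\mathsf V_\varepsilon)$ have zero Cauchy data and satisfy $\mathsf L_\varepsilon U=\mathsf F_0+\mathsf F_1$, with $\mathsf F_1(0)=0$. Then, uniformly in $\varepsilon$,*

$$\|\dot U(t)\|_{\mathsf H}+\|U(t)\|_{\mathsf V_\varepsilon}\le C\int_0^t\big(\|\mathsf F_0\|_{\mathsf H}+\|\dot{\mathsf F}_1\|_{\mathsf V_\varepsilon'}\big)dt'. \tag{21}$$

*The estimate also holds for Galerkin approximations, and for $\varepsilon=0$ if $U$ is piecewise smooth.*

*Proof.* Pair the equation with $\dot U$. The term with $\mathsf C-\mathsf C^*$ vanishes. The terms with $\mathsf M$ and $\mathsf K$ give the derivative of $\frac12\langle\mathsf M\dot U,\dot U\rangle+\frac12\langle\mathsf KU,U\rangle$, up to terms bounded by this energy. Integrate $\langle\mathsf F_1,\dot U\rangle$ by parts in time and apply Gronwall's inequality. $\square$

## 6. Well-posedness of the linearized problem in anisotropic spaces

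**Theorem 6.** *There is $d\in\mathbb N$ with the following property. For $T\le T_0(K)$, every basic state and every flat piecewise smooth $f$, the equation $\Phi'_e(\mathcal U)\delta\mathcal U=f$ has exactly one flat piecewise smooth solution $\delta\mathcal U=R(\mathcal V)f$ satisfying (10). For all $m$,*

$$\|R(\mathcal V)f\|_m\le C_m\big(\|f\|_{m+d}+\|\mathcal V\|_{m+d}\|f\|_d\big). \tag{22}$$

Uniqueness follows from Section 4.3 and Lemma 5 with $\varepsilon=0$. These give $\zeta=0$, $h=0$ and $da=0$, and then $\delta A=0$ because $\delta A_0=0$.

For existence, assume $f\ne0$. Fix a large even integer $d_0$ and an even $m\ge6$, and put

$$N=|f|_{d_0},\qquad \lambda=1+\big(|\mathcal V|_{m+d_0}+|f|_{m+d_0}/N\big)^{1/m}.$$

By (11), for $0\le j\le m$,
$$|\mathcal V|_{d_0-1+j}\le C\lambda^j,\qquad |f|_{d_0-1+j}\le CN\lambda^j .$$
Hence, if $d_0$ is large enough, every coefficient $c$ in (13) and each of its derivatives of order at most four satisfies

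$$|c|_j\le C\lambda^{(j-2)_+},\qquad j\le m+2. \tag{23}$$

Likewise, the sources $f_1,\dots,f_4$ and their derivatives of order at most four are bounded by $CN\lambda^j$ in $|\cdot|_j$. We shall prove that derivatives of weight $j\le m$ of the solution are bounded by $CN\lambda^j$.

### 6.1. Conormal regularity for the regularized problem

Fix $\varepsilon>0$. Given a word $Z_{j_1}\cdots Z_{j_l}$ in the spatial fields, let $\phi_\tau$, $\tau\in\mathbb R^l$ small, be the composition of their flows at times $\tau_1,\dots,\tau_l$. Let $\phi_\tau^*$ act on $\zeta$ as a vector density, on $A'$ as a one-form and on $h$ as a function. This is an isomorphism of both $\mathsf H$ and $\mathsf V_\varepsilon$, and it commutes with div and curl. Conjugating (20) by it gives an equation
$$\mathsf L_{\varepsilon,\tau}U_\tau=\mathsf F_\tau$$
of the same form.

The change of variables $y\mapsto\phi_\tau(y)$ in (17) has three effects:

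* The coefficients are composed with $\phi_\tau$ and multiplied by smooth factors.
* The field $B$ is replaced by $B_\tau=\phi_\tau^*B$.
* The elliptic problems defining $\Upsilon$ and $\Psi$ are replaced by their pull-backs. Here we use that $\phi_\tau$ commutes with the reflection in $r$.

The solution operators of these elliptic problems depend smoothly on $\tau$ in the norms used in Section 4.3. Thus the operators in $\mathsf L_{\varepsilon,\tau}$ are smooth in $(t,\tau)$ in the operator norms listed after (20).

Apply Galerkin's method with a fixed basis of $\mathsf V_\varepsilon$. Differentiate the Galerkin equations in $t$ and use (21) inductively, treating the terms from $\mathsf C^*$ and $\mathsf K$ as $\mathsf F_1$. This bounds all time derivatives. The same argument, by induction on the order in $\tau$, bounds all mixed derivatives.

We obtain a flat solution $U_\tau$, smooth in $(t,\tau)$ with values in $\mathsf V_\varepsilon$. By uniqueness $U_\tau=\phi_\tau^*U$. Therefore all iterated Lie derivatives of $U$ along the $Z_j$ belong to $C^\infty([0,T];\mathsf V_\varepsilon)$.

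### 6.2. Uniform conormal estimates

Let $\mathcal I_l(t)$ be the maximum of
$$\|\partial_t\mathcal ZU(t)\|_{\mathsf H}+\|\mathcal ZU(t)\|_{\mathsf V_\varepsilon}$$
over all words $\mathcal Z$ of length at most $l$ in $\partial_t$ and the Lie derivatives $L_{Z_j}$. Differentiate the conjugated equation $l$ times in $(t,\tau)$ at $\tau=0$, and apply (21). The source contributes $CN\lambda^l$.

Consider a term in which $j\ge1$ derivatives fall on the operator. Let $\bar U$ be the remaining derivative of $U$, of order $l-j$.

Suppose first that no derivative falls on $B_\tau$. The differentiated operators then have the mapping properties listed after (20), uniformly in $\varepsilon$. By (23), they and their time derivatives have norms at most $C\lambda^{j-1}$. We put the terms from $\mathsf C^*$ and $\mathsf K$ into $\mathsf F_1$ and the others into $\mathsf F_0$. Their contribution to (21) involves only
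$$\|\partial_t^2\bar U\|_{\mathsf H},\qquad \|\partial_t\bar U\|_{\mathsf V_\varepsilon},\qquad \|\bar U\|_{\mathsf V_\varepsilon}.$$
It is therefore at most $C\lambda^{j-1}\int_0^t\mathcal I_{l-j+1}$.

Every $\tau$-derivative of $B_\tau$ is tangent to $\Gamma$, hence a combination of the $Z$'s. So the remaining terms arise from (17) by replacing $B\cdot\nabla$ with some $Z$. There are three cases.

1. *The replacement acts only on the test function.* Integrate by parts; there is no boundary term. We get a term $\mathsf F_0$ containing one conormal derivative of $(\bar\zeta,\mathcal K\bar\zeta,\bar h)$. Since $Z\mathcal K\bar\zeta-\mathcal KL_Z\bar\zeta$ is a combination of $\bar\zeta$ and its first conormal derivatives, this term is bounded by $C\lambda^{j-1}\mathcal I_{l-j+1}$.

2. *It acts only on the unknown.* If the other factor is $\tilde\zeta$, $\tilde h$ or $\partial_t\tilde\zeta$, the term is of type $\mathsf F_0$, after integrating by parts in time in the last case. If the other factor is $B\cdot\nabla\tilde\zeta$ or $\operatorname{div}\tilde\zeta$, it is of type $\mathsf F_1$. Only $Z\bar\zeta$ and $\partial_tZ\bar\zeta$ in $L^2$ are needed, so the same bound holds.

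3. *It acts on both.* Then $j\ge2$. Integration by parts gives a term $\mathsf F_0$ containing at most two conormal derivatives of $\bar\zeta$. It is bounded by $C\lambda^{j-2}\mathcal I_{l-j+2}$.

Altogether,
$$\mathcal I_l(t)\le CN\lambda^l+C\sum_{i\le l}\lambda^{l-i}\int_0^t\mathcal I_i\,dt'.$$
Induction and Gronwall's inequality give, uniformly in $\varepsilon$,

$$\mathcal I_l\le CN\lambda^l,\qquad l\le m. \tag{24}$$

Let $\varepsilon\to0$ along a sequence. Since $m$ is arbitrary, a subsequence converges weakly in $\mathsf V_0$ together with all conormal derivatives. The regularizing term in (17) is $O(\sqrt\varepsilon)$. The limit $U$ is flat and satisfies (24), as well as (17) with $\varepsilon=0$ for smooth test functions. It is smooth away from $\Sigma$, where the $Z$'s span the tangent space.

Testing with $\tilde h$ alone and with $\tilde A'$ alone gives (13c) and (13b). Testing with compactly supported $\tilde\zeta$ and $\tilde A'_i=\omega_i\Psi\tilde\zeta$, for which $\tilde a=0$, gives (13a).

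### 6.3. Normal derivatives

We use the splitting into noncharacteristic and characteristic variables, as in [13, Sect. 8]. In the collar put $\zeta^r=\zeta\cdot\nu$. On the plasma side let

$$Y^{I}=(P_2,\ \zeta^r,\ \partial_t\zeta^r,\ B\cdot\nabla\zeta^r,\ h,\ \partial h),\qquad Y^{II}=(\zeta^{\tan},\ \partial_t\zeta^{\tan},\ B\cdot\nabla\zeta^{\tan}).$$

On the vacuum side let $Y^I=(da,h,\partial h)$, with no $Y^{II}$. Write $Y=(Y^I,Y^{II})$, and let $ZY$ stand for all first conormal derivatives. We claim that

$$\partial_rY^I=\ell(Y,ZY,f), \tag{25}$$

$$\partial_tY^{II}+\mathcal A_1\,B\cdot\nabla Y^{II}=\ell(Y,ZY^I,f), \tag{26}$$

where $\mathcal A_1$ has a smooth positive definite symmetrizer and $f$ includes $f_2^0$.

*Proof of (25).* Since $\mathcal S_{22}<0$, the formula for $P_2$ gives $\operatorname{div}\zeta=\ell(Y)$. Hence $\partial_r\zeta^r=\ell(Y,Z\zeta)$. Applying $\partial_t$ and $B\cdot\nabla$ to this identity gives the equations for $\partial_t\zeta^r$ and $B\cdot\nabla\zeta^r$. The normal component of (13a) gives $\partial_rP_2$. Equation (13c) gives $\partial_r^2h$, because $\hat g^{rr}>0$.

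In the vacuum, $d(da)=0$ gives the normal derivatives of the three tangential components of $da$. The Maxwell equations give those of the three components $(da)^{r\beta}$. These six components determine $da$, because $dr$ is not null.

*Proof of (26).* Eliminating $\operatorname{div}\zeta$, we obtain
$$P_i=\mathcal S'_{i0}\partial_t\zeta+\mathcal S'_{i1}B\cdot\nabla\zeta+\ell(P_2,\zeta,h),\qquad \mathcal S'_{ij}=\mathcal S_{ij}-\mathcal S_{i2}\mathcal S_{22}^{-1}\mathcal S_{2j},\qquad i,j\in\{0,1\}.$$
The matrix $\mathcal S'$ is symmetric, and Lemma 1 gives $\mathcal S'_{00}>0>\mathcal S'_{11}$. Restrict its blocks to $\nu^\perp$. With $y_0=\partial_t\zeta^{\tan}$ and $y_1=B\cdot\nabla\zeta^{\tan}$, the tangential part of (13a) reads
$$\mathcal S'_{00}\partial_ty_0+(\mathcal S'_{01}+\mathcal S'_{10})B\cdot\nabla y_0+\mathcal S'_{11}B\cdot\nabla y_1=\ell(Y,ZY^I,f).$$
Together with
$$-\mathcal S'_{11}(\partial_ty_1-B\cdot\nabla y_0)=0,\qquad \partial_t\zeta^{\tan}=y_0,$$
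this is a symmetric hyperbolic system. To regard it as $\mathbb R^3$-valued, add $\nu\otimes\nu$ to $\mathcal S'_{00}$ and $-\nu\otimes\nu$ to $\mathcal S'_{11}$. This changes only terms $\ell(Y)$, and proves (26).

We now show, by induction on $k$ and then on $j$, that

$$\sup_t\|\mathcal DY(t)\|_{L^2}\le CN\lambda^{2k+j}\qquad\text{for }\mathcal D\text{ of type }(k,j),\quad 2k+j\le m. \tag{27}$$

For $k=0$ this follows from (24), also outside the collar for the quantities $\zeta,\mathcal K\zeta,h,\partial h,da$. Let $k\ge1$, so that $\mathcal DY$ is supported in the collar. Commute one factor $D$ to the right, and use (25) and the induction hypothesis for $k-1$. This gives

$$\|\mathcal DY^I\|_{L^2}\le CN\lambda^{2k+j-1}\qquad\text{for type }(k,j),\quad 2k+j\le m+1. \tag{28}$$

Next apply a word $\mathcal D$ of type $(k,j)$ to (26). The terms containing $ZY^I$ are bounded by $CN\lambda^{2k+j}$, by (28) and (23). Since $B\cdot\nabla$ is a combination of the $Z$'s, the commutator $[\mathcal D,\mathcal A_1B\cdot\nabla]$ consists of words of type $(k,j)$ with bounded coefficients and of words already estimated. The latter contribute at most $CN\lambda^{2k+j}$, again by (23).

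We do not yet know that $\mathcal DY^{II}\in L^2$, so we use the weight
$$w_\delta=\big(|r|/(|r|+\delta)\big)^k .$$
The function $w_\delta\mathcal DY^{II}$ and its conormal derivatives belong to $L^2$. Since $B$ is tangent to $\Gamma$, we have $|B\cdot\nabla w_\delta|\le Cw_\delta$ uniformly in $\delta$, and the energy identity has no boundary term. Sum this identity over the words of type $(k,j)$, apply Gronwall's inequality and let $\delta\to0$. This proves (27).

### 6.4. The tame estimate

Since $m$ is arbitrary, $\zeta$, $h$ and $da$ are piecewise smooth. By elliptic regularity so are $a_0$ and $\Psi\zeta$, and hence so is $a$. Integrating (17) by parts now gives (13d) and the last condition in (13e).

Put $\delta X=\nabla X\zeta$ in $Q^+$ and extend it by $\mathcal E$. This defines $\zeta$ in $Q^-$. Then set
$$\delta G=h+\zeta\cdot\nabla G,\qquad \delta A=a+i_\zeta F-d\int_0^t(a+i_\zeta F)_0\,dt'.$$
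The last integral vanishes on $\Sigma$, so this is a permitted change of gauge, and (13e) gives (10). Moreover,
$$\delta A_0=0,\qquad \delta A_i=\int_0^t(da+d\,i_\zeta F)_{0i}\,dt'.$$
By (27) and Sobolev's inequality,
$$|\delta\mathcal U|_{m-6}\le CN\lambda^m\le C\big(|f|_{m+d_0}+|\mathcal V|_{m+d_0}|f|_{d_0}\big).$$
This is (22) with $d=d_0/2+3$, and Theorem 6 is proved. $\square$

## 7. Proof of the existence of smooth solutions

### 7.1. The iterative scheme

For flat $\mathcal V$, not necessarily satisfying (10), put
$$\mathcal F(\mathcal V)=\Phi(\mathcal U^a+\pi\mathcal V),\qquad \mathcal R(\mathcal V)=R(\pi\mathcal V).$$
The function $\mathcal F(\mathcal V)$ is flat, and $\pi\mathcal R=\mathcal R$. After increasing $d$, the estimate (22) holds for $\mathcal R$. For $\|\mathcal V\|_d,\|\mathcal W\|_d\le1$ we also have

$$
\begin{gathered}
\|\mathcal F(\mathcal V)\|_m\le C_m(1+\|\mathcal V\|_{m+d}),\qquad \|\mathcal F'(\mathcal V)\mathcal W\|_0\le C\|\mathcal W\|_d,\\
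\|\mathcal F(\mathcal V+\mathcal W)-\mathcal F(\mathcal V)-\mathcal F'(\mathcal V)\mathcal W\|_0\le C\|\mathcal W\|_d^2,\\
\|\mathcal F'(\mathcal V)\mathcal R(\mathcal V)f-f\|_0\le C\|\mathcal F(\mathcal V)\|_d\,\|\mathcal R(\mathcal V)f\|_d .
\end{gathered}\tag{29}
$$

The first three estimates follow from (11) and Taylor's formula, and the last from (12) and (8). All constants are independent of small $T$.

Following Moser [11], we define
$$\theta_{n+1}=\theta_n^{3/2},\qquad \mathcal V_0=0,\qquad f_n=\mathcal F(\mathcal V_n),\qquad \mathcal W_n=-\mathcal R(\mathcal V_n)f_n,\qquad \mathcal V_{n+1}=\mathcal V_n+S_{\theta_{n+1}}\mathcal W_n .$$

### 7.2. Convergence

Our inductive assumption is
$$\|f_n\|_0\le\theta_n^{-20d},\qquad \|\mathcal W_k\|_d\le\theta_k^{-1}\quad(k<n).$$
If $\theta_0$ is large, Lemma 2 gives $\|\mathcal V_n\|_d\le1$ and $\|\mathcal V_n\|_{d+j}\le C_j\theta_n^j$. Then (29) and (22) give, for all $j$,

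$$\|f_n\|_j\le C_j\theta_n^j,\qquad \|\mathcal W_n\|_j\le C_j\theta_n^{j+d}. \tag{30}$$

Interpolate $\|f_n\|_d$ between the orders $0$ and $10d$, and $\|f_n\|_{2d}$ between the orders $0$ and $20d$. With (22), this yields

$$\|f_n\|_d+\|\mathcal W_n\|_d\le C\theta_n^{2d}\|f_n\|_0^{9/10}. \tag{31}$$

By Lemma 2 and (30), $\|(I-S_{\theta_{n+1}})\mathcal W_n\|_d\le C_j\theta_n^{2d-j/2}$ for every $j$. Hence (29) implies, for every $M$,

$$\|f_{n+1}\|_0\le C\theta_n^{4d}\|f_n\|_0^{9/5}+C_M\theta_n^{-M}. \tag{32}$$

The inductive assumption now gives
$$\|\mathcal W_n\|_d\le C\theta_n^{-16d},\qquad \|f_{n+1}\|_0\le C\theta_n^{-32d}.$$
Since $\theta_{n+1}^{-20d}=\theta_n^{-30d}$, the induction closes for a large $\theta_0$ that does not depend on $T$. It starts for small $T$, because $\Phi(\mathcal U^a)$ is flat.

If $\|f_n\|_0=O(\theta_n^{-\beta})$ with $\beta\ge20d$, then (32) improves $\beta$ to $16\beta/15$. So $\|f_n\|_0$ decays faster than every power of $\theta_n$. By (30), (31) and (11), so does $\|\mathcal W_n\|_j$ for every $j$. Therefore $\mathcal V_n$ converges in all norms, and the limit gives a solution of (9), (10).

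### 7.3. Propagation of the gauge condition

Return to the variables $x$. By Lemma 1 and (8), we have solved (1), (3), (5) and (6) near $\{0\}\times\overline{O_0}$. The metric is $C^1$ and piecewise smooth, hence $C^{1,1}$.

Let $\mathbf n$ be the unit normal to $\Sigma$. By (5), $\mathcal T\mathbf n=q\mathbf n$ on the plasma side and $\mathcal T\mathbf n=\frac14F^2\mathbf n$ on the vacuum side, and these agree. Hence $\mathcal T$ is divergence free in the sense of distributions.

The Bianchi and Ricci identities hold in distributions, as one sees by approximating $g$ in $C^1\cap W^{2,p}$, $p<\infty$. Applied to (6), they give
$$\Box_g\Xi_\beta+\operatorname{Ric}_\beta{}^\alpha\,\Xi_\alpha=0$$
across $\Sigma$. The field $\Xi$ is continuous and piecewise smooth, and $\Sigma$ is not characteristic, so $\Xi\in C^1$.

The initial gauge condition and the Einstein constraints give $\Xi=\partial_t\Xi=0$ at $t=0$ near $\overline{O_0}$, as in [5]. The local energy inequality for the wave equation shows that $\Xi=0$ on $[0,T]\times O_0$, after decreasing $T$. Thus (4) holds, and the existence part of Theorem 3 is proved.

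## 8. Proof of the uniqueness of a smooth solution

Consider a second solution in wave coordinates. By classical uniqueness for the reduced Einstein-Maxwell equations [5], it agrees with ours near $\{0\}\times(O_0\setminus\overline{\Omega^+})$. We may therefore continue it by our solution outside a neighborhood of the body and the collar. This gives a second solution of the reduced equations on $[0,\tau]\times\mathbb T^3$ for some $\tau>0$. In case (B) its exterior field vanishes by the energy inequality, since the flux $\mathcal T(u,\mathbf n)$ is zero on $\Sigma$.

By Section 1.2 we now have two solutions $\mathcal U_1,\mathcal U_2$ of (9), (10), where $\mathcal U_1$ is the one constructed above. They have the same Taylor series at $t=0$, so $\mathcal W=\mathcal U_2-\mathcal U_1$ is flat. Since $\Phi(\mathcal U_1)=0$, formula (12) gives $\Phi'(\mathcal U_1)=\Phi'_e(\mathcal U_1)$. By Taylor's formula,
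$$\Phi'_e(\mathcal U_1)\mathcal W=f,\qquad \|f\|_d\le C\|\mathcal W\|_{d+2}^2 .$$
Theorem 6 and (11), applied on $[0,\tau]$, give
$$\|\mathcal W\|_0\le C\|\mathcal W\|_{d+2}^2\le C\|\mathcal W\|_0\|\mathcal W\|_{2d+4},$$
with $C$ independent of small $\tau$. The last factor tends to zero with $\tau$, because $\mathcal W$ is flat. Hence $\mathcal W=0$ for small times, and Theorem 3 is proved. $\square$

## Appendix A. Smoothing operators

We prove Lemma 2. By a partition of unity it suffices to work in a boundary chart $(t,y',r)$, $r\ge0$; interior charts and $\Sigma$ are simpler. Extend flat functions by zero to $t<0$. The norm $|w|_m$ is equivalent to
$$\max_{|\alpha|+i+2k\le m}\ \sup\big|r^i\partial_r^{i+k}\partial_{t,y'}^\alpha w\big| .$$
For $\tau\ge0$, this expression does not increase under any of the substitutions
$$t\mapsto t-\tau,\qquad y'_j\mapsto y'_j-\tau,\qquad r\mapsto e^{-\tau}r,\qquad r\mapsto r+\tau .$$

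Choose a Schwartz function $\varrho$, supported in $[0,\infty)$, with integral one and all higher moments zero. It exists by [6]. Set
$$\tilde S_\theta w=\int w\Big(t-\frac{\tau_0}\theta,\ y'-\frac{(\tau_2,\tau_3)}\theta,\ e^{-\tau_1/\theta}r+\frac{\tau_4}{\theta^2}\Big)\prod_{i=0}^4\varrho(\tau_i)\,d\tau .$$
This operator preserves flatness and uses only values at earlier times.

Each of the derivatives $\partial_t$, $\partial_{y'}$, $r\partial_r$ can be moved onto the kernel at the cost of $\theta$, and $\partial_r$ at the cost of $\theta^2$. Let $j$ be even. From a derivative $(r\partial_r)^i\partial_r^k\partial^\alpha$ of weight at most $m+j$, we can move either all factors or factors of total weight exactly $j$. Hence
$$|\tilde S_\theta w|_{m+j}\le C\theta^j|w|_m .$$
Taylor's formula for each of the five semigroups, with the moment conditions, gives
$$|w-\tilde S_\theta w|_m\le C\theta^{-j}|w|_{m+j}.$$
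Take $S_\theta=\tilde S_{\sqrt\theta}$. $\square$

## Appendix B. Examples of initial data

Let $\kappa>0$. Consider the static metric
$$-e^{2a_0}dt^2+dy_1^2+e^{2a_2}dy_2^2+e^{2a_3}dy_3^2,\qquad a_j=a_j(y_1),\qquad (y_2,y_3)\in\mathbb T^2 .$$
For $|y_1|<\delta$ take a plasma at rest, with constant entropy and a field of constant nonzero length along $\partial_2$. Outside take $E=0$ and $H$ along $\partial_3$. With $q=\mathcal T^1_1$, the field equations reduce to
$$a_j''+a_j'(a_0'+a_2'+a_3')=-\kappa\big(\mathcal T^j_j-\tfrac12\operatorname{tr}\mathcal T\big),\qquad q'+\sum_ja_j'(q-\mathcal T^j_j)=0,$$
where $j=0,2,3$. They are supplemented by the constraint $a_0'a_2'+a_0'a_3'+a_2'a_3'=\kappa q$, which they propagate.

This is a regular system of ordinary differential equations. Solve it near $y_1=0$ with $q>0$. Continue the solution beyond $y_1=\pm\delta$, keeping $a_j,a_j'$ continuous and starting with $|H|^2=2q$. We obtain an exact solution satisfying (A).

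Embed the slice as a neighborhood of a torus of revolution in $\mathbb R^3$. The function $t$ is a wave coordinate. Near each component of $\Gamma$, solve $\Box_gx^i=0$ with the Cauchy data of the embedding on that component. These data are trigonometric polynomials, so this is again a system of ordinary differential equations. Its solutions are $C^2$ and piecewise smooth. Patch them to the embedding in a thin collar, and choose $\partial_tg_{0\alpha}$ elsewhere so that $\Xi=0$. The resulting data are admissible. They are compatible, because near $\Gamma$ they come from an exact solution in wave coordinates.

Now perturb the two fundamental forms of the slice, the entropy and the divergence free field $B$. The perturbation may be arbitrary, provided it is small and compactly supported in $\Omega^+$. The Einstein constraints then determine $n$ and $u$ pointwise. Indeed, by (2), the map from $(n,u)$ to the energy and momentum densities is locally invertible at a state of rest. After resetting $\partial_tg_{0\alpha}$, we obtain an infinite-dimensional family of data without symmetry that satisfy (A).

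The same construction applies to a static fluid ball with $n>0$ on its surface, matched to a Schwarzschild exterior. It gives magnetized data that satisfy (B).

## References

[1] A. Achterberg, Variational principle for relativistic magnetohydrodynamics, *Phys. Rev. A* 28 (1983).

[2] S. Alinhac, Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels, *Comm. Partial Differential Equations* 14 (1989).

[3] L. Andersson, T. A. Oliynyk, B. G. Schmidt, Dynamical compact elastic bodies in general relativity, arXiv:1410.4894.

[4] I. B. Bernstein, E. A. Frieman, M. D. Kruskal, R. M. Kulsrud, An energy principle for hydromagnetic stability problems, *Proc. Roy. Soc. London A* 244 (1958).

[5] Y. Choquet-Bruhat, *General Relativity and the Einstein Equations*, Oxford University Press, 2009.

[6] A. J. Durán, The Stieltjes moments problem for rapidly decreasing functions, *Proc. Amer. Math. Soc.* 107 (1989).

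[7] S. Chen, On the initial-boundary value problems for quasilinear symmetric hyperbolic system with characteristic boundary, *Chinese Ann. Math.* 3 (1982).

[8] D. Ginsberg, H. Lindblad, On the local well-posedness for the relativistic Euler equations for a liquid body, arXiv:2109.01899.

[9] H. Lindblad, Well posedness for the motion of a compressible liquid with free surface boundary, *Comm. Math. Phys.* 260 (2005).

[10] S. Miao, S. Shahshahani, Well-posedness for the free boundary hard phase model in general relativity, arXiv:2112.05285.

[11] J. Moser, A new technique for the construction of solutions of nonlinear differential equations, *Proc. Nat. Acad. Sci. USA* 47 (1961).

[12] T. A. Oliynyk, Dynamical relativistic liquid bodies, arXiv:1907.08192.

[13] P. Secchi, Y. Trakhinin, Well-posedness of the plasma-vacuum interface problem, *Nonlinearity* 27 (2014); arXiv:1301.5238.

[14] P. Secchi, Y. Trakhinin, T. Wang, Stability and existence of relativistic plasma-vacuum interfaces, arXiv:2604.26864.

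[15] R. T. Seeley, Extension of $C^\infty$ functions defined in a half space, *Proc. Amer. Math. Soc.* 15 (1964).

[16] M. E. Taylor, *Partial Differential Equations II*, Springer, 1996.

[17] Y. Trakhinin, On the well-posedness of a linearized plasma-vacuum interface problem in ideal compressible MHD, *J. Differential Equations* 249 (2010).

[18] Y. Trakhinin, Stability of relativistic plasma-vacuum interfaces, arXiv:1006.1089.

[19] Y. Trakhinin, On violent instability of a plasma-vacuum interface for an incompressible plasma flow and a nonzero displacement current in vacuum, arXiv:1812.08675.

[20] Y. Trakhinin, T. Wang, Well-posedness of free boundary problem in non-relativistic and relativistic ideal compressible magnetohydrodynamics, arXiv:1912.11924.
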